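# Sharp Finiteness Numbers for Smooth Interpolation in the Plane via Fourier–Motzkin Elimination

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Fefferman, the norm of the best $C^{k,1}(\mathbb R^n)$ interpolant of a data set is determined, up to a constant factor, by subsets of boundedly many points. The least such bound is the finiteness number $N(k,n)$. Its value has been known only on the line and for $k\le 1$. We prove that $N(k,2)=(k+2)!$ for every $k\geq1$, which settles the planar case of a conjecture of Shvartsman. The previous upper bound in the plane was of order $2^{(k+1)(k+2)/2}$. In higher dimensions we lower the known upper bound and show that the conjectured value is a lower bound.

The upper bounds use Fourier–Motzkin Elimination as a proof technique. We eliminate the unknown derivatives one cluster of points at a time, and we track the multipliers that the resulting inequalities place on the data.

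*Keywords:* Whitney extension problem; finiteness principle; Fourier–Motzkin Elimination; interpolation; divided differences

## 1 Introduction

Whitney's extension problem asks when a function on a set $E\subseteq\mathbb R^n$ is the restriction of a smooth function. For the space $C^{k,1}$ of functions with Lipschitz $k$-th derivatives, the answer is a finiteness principle. There is a number $N$, depending only on $k$ and $n$, such that the data extend whenever all their $N$-point subsets extend with uniformly bounded norms. This was conjectured by Brudnyi and Shvartsman (1994) and proved by Fefferman (2005); see Fefferman (2009) for a survey.

The least admissible $N$, written $N(k,n)$, tells how many data points an extension criterion must inspect at once. On the line, divided differences give $N(k,1)=k+2$ (Whitney, 1934). For first-order smoothness, $N(1,n)=3\cdot2^{n-1}$ (Shvartsman, 1987; Brudnyi and Shvartsman, 2001). In general, Bierstone and Milman (2007) and Shvartsman (2008) proved that $N(k,n)\le 2^D$, where $D=\binom{n+k}{k}$. The latter paper conjectures that the true value is

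$$N^*(k,n)=\prod_{d=0}^{k}(k-d+2)^{\binom{n+d-2}{d}}. \tag{1}$$

To our knowledge, no value with $k\ge2$ and $n\ge2$ has been determined. This paper determines all values with $n=2$.

Our use of elimination in Lemma 1 follows work in adaptive robust optimization. There, Bertsimas, ten Eikelder, den Hertog and Trichakis (2020), building on Zhen, den Hertog and Sim (2018), use Fourier–Motzkin Elimination (FME) to prove structural results. They do not list the eliminated system. They record which original constraints enter each derived inequality, and with which multipliers. Interpolation has a similar form, with the unknown derivatives as the variables to be eliminated. A small example shows this.

**Example 1.** Let $k=1$ and $n=2$. Take $R$ large and $\delta=1/R$. Let $S$ consist of the flat triangle $(0,0),(1,\delta),(2,0)$ and its translate by $(R,0)$. Put $a=f(0,0)-2f(1,\delta)+f(2,0)$, and let $a'$ be the same expression on the translate.

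Suppose that $F$ interpolates $f$ and has an $M$-Lipschitz gradient. The unknowns $u=\partial_yF(1,0)$ and $u'=\partial_yF(R+1,0)$ satisfy

$$|a+2\delta u|\le2M,\qquad |a'+2\delta u'|\le 2M,\qquad |u-u'|\le RM.$$

Eliminating $u$ and $u'$ gives $|a-a'|\le6M$, an inequality on all six data points.

No five points reveal this inequality. Let $f$ be $1$ at $(1,\delta)$ and $0$ elsewhere, so that $M\ge1/3$. If $(R+1,\delta)$ is omitted, then $y/\delta$ fits the data. If another point is omitted, then $0$ or $y/\delta$ fits after adding an affine function of $x$ near the incomplete triangle. Cutting this function off at distance $R/2$ gives $M=O(1/R)$. ▲

The example builds its inequality in two rounds. Three points isolate $\partial_yF$, and two such triples eliminate it. For larger $k$, we must rule out every other way of building long irredundant inequalities, on point sets with many different scales.

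### Findings and Contributions

1. *The Finiteness Number in the Plane.* We prove that $N(k,2)=(k+2)!$ for all $k\ge1$. This is the value (1).
2. *Bounds in Higher Dimensions.* For $n\ge3$ we prove that $N^*(k,n)\le N(k,n)\le(k+2)(k+1)2^{D-2k-1}$. The bounds agree for $k=1$. For $k\ge2$ and $n\ge3$ they do not, and the conjecture remains open there.
3. *FME as a Proof Technique for Interpolation.* For each cluster of points we count the ways of reweighting a derived inequality, and the derivatives that the cluster determines. Each elimination step trades the first count for the second. Together they bound the size of the cluster.

The closest earlier works are Bierstone and Milman (2007) and Shvartsman (2008). Like them, we start from Fefferman's theorem and organize a bounded point set into a tree. Their Helly-type arguments pay a factor $2$ for each of the $D$ Taylor coefficients. We pay only a factor $\ell+1$ for a row of $\ell$ coefficients. The row-by-row count in Lemma 5 is the classical staircase argument for initial ideals. Our lower bound iterates the classical configuration of Example 1. We prove it in full, but the main novelty is the upper bound.

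### Notation and Organization

Throughout, $k\ge1$, $n\ge2$ and $m=k+1$. The space of real polynomials of degree at most $k$ on $\mathbb R^n$ is $\mathcal P$, and $D=\dim\mathcal P$. We identify $\varphi\in\mathbb R^D$ with the functional on $\mathcal P$ given by $X^\alpha\mapsto\varphi_\alpha$. For a weight vector $\nu$ on a finite set, $\nu(f)=\sum_p\nu_pf(p)$, and $g\nu$ is the pointwise product.

Section 2 states the results. Section 3 proves the upper bounds, Section 4 proves the lower bound, and Section 5 concludes. Appendix A contains the proofs of the lemmas.

## 2 Finiteness Numbers

Let $[F]$ be the largest Lipschitz constant of a $k$-th order partial derivative of $F$. Let $\|F\|$ be the maximum of $[F]$ and the numbers $\sup|\partial^\alpha F|$ with $|\alpha|\le k$. For data $f$ on a set containing $S$, put

$$\|f\|_S=\inf\{\|F\|: F=f\text{ on }S\}.$$

**Definition 1 (Finiteness number).** An integer $N$ is *admissible* if there is a constant $A=A(k,n)$ such that

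$$\|f\|_E\le A\max\{\|f\|_S: S\subseteq E,\ |S|\le N\}$$

for every finite $E\subset\mathbb R^n$ and every $f:E\to\mathbb R$. The least admissible integer is $N(k,n)$. ■

By the Arzelà–Ascoli theorem, allowing infinite sets $E$ gives the same number. We use one external result: *an admissible integer exists for all $k$ and $n$* (Fefferman, 2005).

**Theorem 1.** *For every $k\ge1$, $N(k,2)=(k+2)!$.*

**Theorem 2.** *For every $k\ge1$ and $n\ge3$,*

$$N^*(k,n)\le N(k,n)\le(k+2)(k+1)\,2^{D-2k-1}.$$

Table 1 compares Theorem 1 with the earlier bound. In three dimensions, Theorem 2 gives $288\le N(2,3)\le384$, whereas $2^D=1024$.

*Table 1: Finiteness numbers in the plane.*

| $k$ | 1 | 2 | 3 | 4 | 5 |
|---|---|---|---|---|---|
| $2^D$ | 8 | 64 | 1,024 | 32,768 | 2,097,152 |
| $N(k,2)$ | 6 | 24 | 120 | 720 | 5,040 |

## 3 Properties of Critical Sets

We prove the upper bounds in three steps. First, we use FME to find a set of $N(k,n)$ points carrying an inequality that cannot be reweighted. Second, we follow the possible reweightings through the clusters of this set. Third, we use them to bound the size of every cluster.

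### 3.1 Eliminating the unknown derivatives

It is convenient to treat a sequence of configurations as a single one. Let $K$ be the ultrapower of $\mathbb R$ by a nonprincipal ultrafilter on $\mathbb N$. It is a real closed field. For $a,b\in K$ we write:

- $a\lesssim b$ if $|a|\le A|b|$ for some real $A$;
- $a\ll b$ if $|a|\le\varepsilon|b|$ for every real $\varepsilon>0$;
- $\operatorname{st}a$ for the real number with $a-\operatorname{st}a\ll1$, when $a\lesssim1$.

A finite set $S\subset K^n$ with data $f:S\to K$ represents a sequence of real data sets. Their norms define $\|f\|_S\in K$.

**Definition 2 (Clusters).** The *top clusters* of $S$ are the classes of the relation $|p-q|\ll1$. They have *scale* $t_C=1$. If a cluster $C$ has diameter $r>0$, its *children* are the classes in $C$ of the relation $|p-q|\ll r$. They are clusters of scale $r$. In each cluster $C$ we fix a point $p_C$. ■

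Every cluster satisfies $\operatorname{diam}C\ll t_C\lesssim1$, and its distance to the rest of $S$ is $\gtrsim t_C$. Every singleton is a cluster.

Up to constant factors, interpolation with norm $M$ is the linear system

$$f(p)=\sum_{C\ni p}\ \sum_{|\alpha|\le k}u_{C,\alpha}\,t_C^{\,m-|\alpha|}(p-p_C)^\alpha\quad(p\in S),\qquad |u_{C,\alpha}|\le M. \tag{2}$$

We eliminate the variables $u$. For multipliers $\nu\in K^S$ on the equations, define

$$\nu[C,\alpha]=\sum_{p\in C}\nu_p(p-p_C)^\alpha,\qquad \Phi_C(\nu)=\big(t_C^{\,m-|\alpha|}\,\nu[C,\alpha]\big)_{|\alpha|\le k},$$

and let $\|\nu\|_*=\sum_{C}\sum_{|\alpha|\le k}|\Phi_C(\nu)_\alpha|$.

**Lemma 1.** *Let $S\subset K^n$ be finite and $f:S\to K$.*

*(i) If $\nu$ vanishes outside $S'\subseteq S$, then $\nu(f)\lesssim\|\nu\|_*\|f\|_{S'}$.*

*(ii) There is a $\mu$ with $\|\mu\|_*=1$ and $\|f\|_S\lesssim\mu(f)$.*

*Proof.* See Appendix A.1. □

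**Definition 3 (Critical set).** A pair $(S,\mu)$ with $\|\mu\|_*=1$ is *critical* if $\operatorname{st}g$ is constant on $S$ whenever $g\in K^S$ satisfies $|g|\lesssim1$ and $\|g\mu\|_*\lesssim1$. ■

In a critical pair, no substantially different reweighting of the multipliers $\mu$ gives an inequality of comparable strength.

**Lemma 2.** *There is a critical pair $(S,\mu)$ with $|S|=N(k,n)$. In any critical pair, $S$ is a single top cluster.*

*Proof.* See Appendix A.2. □

### 3.2 Tracking the multipliers

Fix a critical pair $(S,\mu)$. For a cluster $C$ and $g\in K^C$, put

$$\|g\|_C^2=\sum_{p\in C}g_p^2+\sum_{C'\subsetneq C}|\Phi_{C'}(g\mu)|^2,$$

where $C'$ runs over clusters and $|\cdot|$ is the Euclidean norm. This is the cost of the reweighting $g$ inside $C$.

**Definition 4 (Reweightings and determined functionals).** For a cluster $C$, define the real vector spaces

$$\begin{aligned}
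V_C&=\{\operatorname{st}g:\ \|g\|_C\lesssim1,\ |\Phi_C(g\mu)|\lesssim1\}\subseteq\mathbb R^C,\\
W_C&=\{\operatorname{st}\Phi_C(g\mu):\ \|g\|_C\ll1,\ |\Phi_C(g\mu)|\lesssim1\}\subseteq\mathbb R^D.
\end{aligned}$$

Their dimensions are $v_C$ and $w_C$. ■

The space $V_C$ holds the reweightings that are still available after the variables of $C$ have been eliminated. The space $W_C$ holds the combinations of derivatives that $C$ determines at negligible cost.

Since $\|\mu\|_*=1$, every $V_C$ contains the constants, so $v_C\ge1$. A singleton has $(w_C,v_C)=(0,1)$, because there $|\Phi_C(g\mu)|\lesssim\|g\|_C$. Criticality says that $v_S=1$.

**Example 2.** Take $R\gg1$ in Example 1, shrink the set to infinitesimal diameter, and let $\mu$ be the normalized weights of $a-a'$. Each triangle determines $F$ and $\partial_xF$, and has $(w,v)=(2,1)$. The two triangles together offer two independent reweightings. Eliminating $\partial_yF$ removes one of them and determines one more derivative. The whole set therefore has $(w,v)=(3,1)$. ▲

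The next two lemmas show that this behavior is general.

**Lemma 3.** *The annihilator $W_C^\perp\subseteq\mathcal P$ is closed under multiplying by a linear form and discarding the terms of degree $k+1$.*

*Proof.* See Appendix A.3. □

Let $C$ have diameter $r>0$ and children $C_1,\dots,C_s$. The points $z_i=\operatorname{st}\big((p_{C_i}-p_C)/r\big)\in\mathbb R^n$ are distinct. Let $Y_C$ be the span of the functionals $P\mapsto\varphi\big(P(z_i+\cdot)\big)$ with $\varphi\in W_{C_i}$ and $1\le i\le s$.

**Lemma 4.** *We have $w_C-\dim Y_C\ \ge\ \sum_i v_{C_i}-v_C\ \ge\ 0$.*

*Proof.* See Appendix A.4. □

Thus every lost reweighting is paid for by a newly determined functional. It remains to bound $\dim Y_C$ from below.

**Definition 5 (Staircase).** A *staircase* assigns to each $\beta\in\mathbb N^{n-1}$ with $|\beta|\le k$ an integer $b_\beta$ with $0\le b_\beta\le m-|\beta|$, and is nonincreasing in each coordinate of $\beta$. Its size is $|b|=\sum_\beta b_\beta$. The *sum* of two staircases is the staircase

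$$(b\oplus b')_\beta=\min\{b_\beta+b'_\beta,\ m-|\beta|\}.\qquad ■$$

**Lemma 5.** *There are staircases $b^1,\dots,b^s$ with $|b^i|=w_{C_i}$ and $\dim Y_C\ge|b^1\oplus\dots\oplus b^s|$.*

*Proof.* See Appendix A.5. □

### 3.3 The size of a critical set

Define a sequence of lengths with sum $D$ by

$$(\ell_1,\dots,\ell_h)=\begin{cases}(m,m-1,m-2,\dots,1)&\text{if }n=2,\\ (m,m-1,1,\dots,1)&\text{if }n\ge3.\end{cases}$$

Put $L_q=\sum_{i\le q}\ell_i$ and $\Pi_q=\prod_{i\le q}(\ell_i+1)$. Every integer $w$ with $0\le w\le D$ can be written uniquely as $w=L_q+a$, with $0\le a<\ell_{q+1}$ or $(q,a)=(h,0)$. For integers $v\ge1$ set

$$G(w,v)=\Pi_q\,(a+v).$$

In Example 2, $G(2,1)=3$ and $G(3,1)=6$ are exactly the sizes of the clusters.

**Lemma 6.** *The function $G$ has the following properties.*

*(i) $G(w,v+1)\le G(w+1,v)$ for $w<D$.*

*(ii) $G$ is nondecreasing in each argument.*

*(iii) $G(|b|,v)+G(|b'|,v')\le G(|b\oplus b'|,\,v+v')$ for all staircases $b,b'$.*

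*Proof.* See Appendix A.7. □

We can now bound the finiteness number.

**Theorem 3.** *We have $N(k,n)\le\Pi_h$.*

*Proof.* Take the critical pair of Lemma 2. We show by induction that $|C|\le G(w_C,v_C)$ for every cluster $C$. For a singleton, both sides equal $1$.

Let $C$ have children $C_i$, and put $\bar v=\sum_iv_{C_i}$. The induction hypothesis, Lemma 5 and Lemma 6(ii)–(iii) give

$$|C|\le\sum_iG(w_{C_i},v_{C_i})\le G(\dim Y_C,\bar v).$$

By Lemma 4, $\dim Y_C+\bar v-v_C\le w_C\le D$, and $1\le v_C\le\bar v$. Applying Lemma 6(i) a total of $\bar v-v_C$ times, and then Lemma 6(ii), gives

$$G(\dim Y_C,\bar v)\le G(\dim Y_C+\bar v-v_C,\ v_C)\le G(w_C,v_C).$$

This completes the induction. Since $v_S=1$, we obtain $N(k,n)=|S|\le G(D,1)=\Pi_h$. □

## 4 Constructing Extremal Sets

The lower bound is obtained over the real numbers. Write points as $(x,y)\in\mathbb R\times\mathbb R^{n-1}$. We place the data on lines parallel to the $x$-axis and add one line at a time.

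Let $r_d=\binom{n-1+d}{d}$ be the dimension of the polynomials in $y$ of degree at most $d$. For $1\le i\le r_k$, let $d_i$ be the least $d$ with $r_d\ge i$, and put $\lambda_i=m-d_i$. Exactly $\binom{n+d-2}{d}$ indices have $d_i=d$. Hence $\prod_{i\le r_k}(\lambda_i+1)=N^*(k,n)$.

**Lemma 7.** *For each $i\le r_k$ there is a constant $A_i=A_i(k,n)$ with the following property. For every $\varepsilon>0$ there are a set $\Gamma\subset\mathbb R^{n-1}$ of $i$ points, a set $S\subset\mathbb R\times\Gamma$ of $\prod_{j\le i}(\lambda_j+1)$ points, and nonzero weights $\mu_p$, $p\in S$, such that:*

*(a) $|\mu(F)|\le A_i[F]$ for all $F$ with $[F]<\infty$. In particular, $\mu$ annihilates $\mathcal P$.*

*(b) For distinct $p,q\in S$ there is a smooth compactly supported $H$ with $[H]\le\varepsilon$, $\mu_pH(p)=1$, $\mu_qH(q)=-1$, and $H=0$ on the rest of $S$.*

*(c) Every $P\in\mathcal P$ that vanishes on $S$ vanishes on $\mathbb R\times\Gamma$.*

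*(d) For every $d$, the set $\Gamma$ imposes $\min\{i,r_d\}$ independent conditions on the polynomials in $y$ of degree at most $d$.*

*Proof.* See Appendix A.8. □

**Theorem 4.** *We have $N(k,n)\ge N^*(k,n)$.*

*Proof.* Apply Lemma 7 with $i=r_k$. Fix $p\in S$, and let $f$ equal $1/\mu_p$ at $p$ and $0$ elsewhere. By (a), every interpolant has $[F]\ge1/A_i$. For each $q\in S$, the data on $S\setminus\{q\}$ have a compactly supported interpolant with $[H]\le\varepsilon$. This follows from (b) if $q\ne p$, and we take $H=0$ if $q=p$.

Now shrink the set by a factor $\tau$, replacing each function $F$ by $\tau^mF(\cdot/\tau)$. This preserves $[F]$. For small $\tau$, the derivatives of order at most $k$ of the finitely many functions $H$ are bounded by $\varepsilon$. The rescaled data thus have norm at least $1/A_i$, and norm at most $\varepsilon$ on every proper subset. Since $\varepsilon$ is arbitrary, no integer below $|S|=N^*(k,n)$ is admissible. □

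*Proof of Theorems 1 and 2.* Combine Theorems 3 and 4. For $n=2$, both $\Pi_h$ and $N^*(k,2)$ equal $(k+2)!$. For $n\ge3$, we have $\Pi_h=(m+1)\,m\,2^{D-2m+1}=(k+2)(k+1)2^{D-2k-1}$. □

## 5 Conclusion

We determined the finiteness number of $C^{k,1}(\mathbb R^2)$ for every $k$. Viewing interpolation through FME reduced the question to the size of an inequality that cannot be reweighted. Two dimension counts per cluster were enough to bound that size exactly.

Lemmas 1–5 hold in every dimension, and the loss for $n\ge3$ occurs in Lemma 6. In the plane a staircase has one row of each length, so its size says enough about how it grows under merging. In higher dimensions rows of different lengths can fill in many orders. Proving (1) there appears to require more information about a cluster than the pair $(w_C,v_C)$. General moduli of continuity, which Shvartsman's conjecture also covers, are another direction for future work.

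## A Technical Lemmas and Proofs

### A.1 Proof of Lemma 1

Estimates for functions are applied to the members of the representing sequences, with constants that do not depend on the index.

*Step 1: System (2) describes interpolation.* Let $F$ interpolate $f$, and let $T_C$ be its Taylor polynomial of degree $k$ at $p_C$. Put $P_C=T_C$ for a top cluster, and $P_C=T_C-T_{C^+}$ if $C$ has parent $C^+$. By Taylor's theorem,

$$\partial^\alpha P_C(p_C)\lesssim\|F\|\,t_C^{\,m-|\alpha|}\qquad(|\alpha|\le k).$$

The sum $\sum_{C\ni p}P_C(p)$ telescopes to $F(p)$. Hence (2) is feasible with $M\lesssim\|F\|$.

Conversely, let (2) be feasible, and let $P_C$ be the polynomial contributed by $C$. Choose a real $\sigma>0$ such that each cluster has distance at least $\sigma t_C$ from the rest of $S$. Let $\theta$ be smooth, equal to $1$ on the ball of radius $1/2$, and zero outside the open unit ball. Then

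$$F=\sum_C\theta\Big(\frac{\cdot-p_C}{\sigma t_C}\Big)P_C$$

interpolates $f$. Since $t_C\lesssim1$ and there are fewer than $2|S|$ clusters, $\|F\|\lesssim M$.

*Step 2: Elimination.* Write each equation of (2) as two inequalities and eliminate $u$ by FME, which is valid over any ordered field. The result is a finite system. Each of its inequalities is a nonnegative combination of the original ones in which $u$ cancels.

Let $\nu_p$ be the net multiplier of the equation at $p$ in such a combination. The equations give $u_{C,\alpha}$ the coefficient $\Phi_C(\nu)_\alpha$. To cancel it, the two bounds on $u_{C,\alpha}$ need multipliers with sum at least $|\Phi_C(\nu)_\alpha|$. The derived inequality therefore reads $\nu(f)\le\rho M$ with $\rho\ge\|\nu\|_*$.

On the other hand, (2) implies $|\nu(f)|\le\|\nu\|_*M$ for every $\nu$. The least feasible $M$ is thus $\max\{\nu(f):\|\nu\|_*=1\}$. With Step 1 this proves (ii).

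For (i), apply the same inequality to $F|_S$, where $F$ is a nearly optimal interpolant on $S'$. Since $\nu$ vanishes outside $S'$, we have $\nu(f)=\nu(F)$. □

### A.2 Proof of Lemma 2

Let $N=N(k,n)$, which is finite by Fefferman's theorem. Since $N-1$ is not admissible, there are data sets whose norms tend to infinity while all subsets of at most $N-1$ points have norm at most $1$. Since $N$ is admissible, they contain $N$-point subsets whose norms tend to infinity.

These subsets define $S\subset K^n$ and $f$ with $|S|=N$, $\|f\|_S\gg1$, and $\|f\|_{S'}\le1$ for all $S'\subsetneq S$. By Lemma 1(ii) there is a $\mu$ with $\|\mu\|_*=1$ and $\mu(f)\gg1$.

Let $|g|\lesssim1$ and $\|g\mu\|_*\lesssim1$. For $p\in S$, the vector $(g-g_p)\mu$ vanishes at $p$ and has norm $\lesssim1$. By Lemma 1(i), $(g\mu)(f)-g_p\,\mu(f)\lesssim1$. Subtracting the same estimate for $q$ gives $(g_p-g_q)\mu(f)\lesssim1$, so $g_p-g_q\ll1$. Thus $(S,\mu)$ is critical.

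Finally, the indicator $g$ of a top cluster satisfies $\|g\mu\|_*\le\|\mu\|_*$. In a critical pair it must be constant, so there is only one top cluster. □

### A.3 Proof of Lemma 3

We first show that moments of order $m$ are controlled automatically:

$$(g\mu)[C,\alpha]\lesssim\|g\|_C\qquad(|\alpha|=m). \tag{3}$$

For a singleton the left side is zero. Otherwise let $r=\operatorname{diam}C$, and expand $(p-p_C)^\alpha$ around $p_{C_i}$ on each child $C_i$. This gives terms bounded by real multiples of $r^{m-|\alpha'|}\,\big|(g\mu)[C_i,\alpha']\big|$ with $\alpha'\le\alpha$. For $|\alpha'|\le k$, this quantity is the absolute value of an entry of $\Phi_{C_i}(g\mu)$. For $\alpha'=\alpha$, it is $\lesssim\|g\|_{C_i}$ by induction. This proves (3).

Now let $\varphi=\operatorname{st}\Phi_C(g\mu)\in W_C$ with $\|g\|_C\ll1$. Fix a coordinate $j$, and put $g'_p=g_p\,(p-p_C)_j/t_C$. For every cluster $C'\subseteq C$,

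$$(g'\mu)[C',\alpha]=\frac{(p_{C'}-p_C)_j}{t_C}\,(g\mu)[C',\alpha]+\frac1{t_C}\,(g\mu)[C',\alpha+e_j].$$

For $C'\subsetneq C$ we have $|p_{C'}-p_C|\lesssim t_C$ and $t_{C'}\lesssim t_C$. Together with (3), this gives $|\Phi_{C'}(g'\mu)|\lesssim\|g\|_C$. Also $|g'_p|\le|g_p|$, so $\|g'\|_C\ll1$.

For $C'=C$ the identity gives $\Phi_C(g'\mu)_\alpha=\Phi_C(g\mu)_{\alpha+e_j}$ if $|\alpha|<k$. If $|\alpha|=k$, it gives $\Phi_C(g'\mu)_\alpha\ll1$, by (3).

Hence $W_C$ contains the functional that first multiplies by $X_j$, then truncates, and then applies $\varphi$. Passing to annihilators proves the lemma. □

### A.4 Proof of Lemma 4

Let $\Lambda=\{g\in K^C:\|g\|_C\lesssim1\}$, and let $\bar\Lambda$ be its quotient by $\{g:\|g\|_C\ll1\}$. Let $X\subseteq\bar\Lambda$ be the image of $\{g\in\Lambda:|\Phi_C(g\mu)|\lesssim1\}$.

*The codimension of $X$ is $w_C$.* The singular value decomposition holds over the real closed field $K$. It gives a $\|\cdot\|_C$-orthonormal basis $g^1,\dots,g^{|C|}$ whose images $\Phi_C(g^j\mu)$ are orthogonal, with lengths $\sigma_j$.

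The classes of the $g^j$ form a real basis of $\bar\Lambda$, and those with $\sigma_j\lesssim1$ span $X$. The vectors $\operatorname{st}\big(\Phi_C(g^j\mu)/\sigma_j\big)$ with $\sigma_j\gg1$ form a basis of $W_C$. Thus $\dim\bar\Lambda-\dim X=w_C$.

*Two maps on $\bar\Lambda$.* By definition,

$$\|g\|_C^2=\sum_i\big(\|g\|_{C_i}^2+|\Phi_{C_i}(g\mu)|^2\big).$$

Therefore $g\mapsto\operatorname{st}g$ induces a surjection $\pi:\bar\Lambda\to\bigoplus_iV_{C_i}$, and $\pi(X)=V_C$. In particular, $v_C\le\sum_iv_{C_i}$.

For $g\in\Lambda$ and $P\in\mathcal P$, define

$$\Psi(g)(P)=r^m\sum_{p\in C}g_p\mu_p\,P\Big(\frac{p-p_C}{r}\Big).$$

Each child has scale $r$, so $\operatorname{st}\Psi(g)(P)=\sum_i\operatorname{st}\Phi_{C_i}(g\mu)\big(P(z_i+\cdot)\big)$. Hence $\Psi$ induces a linear map $\bar\Psi:\bar\Lambda\to\mathbb R^D$. It has two properties.

- $X\subseteq\ker\bar\Psi$. Indeed, $\Psi(g)_\alpha=(r/t_C)^{m-|\alpha|}\,\Phi_C(g\mu)_\alpha$, with $r\ll t_C$ and $m-|\alpha|\ge1$.
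- $Y_C\subseteq\bar\Psi(\ker\pi)$. Indeed, each $\varphi\in W_{C_i}$ comes from a vector $g$ on $C_i$ with $\|g\|_{C_i}\ll1$. Extended by zero, this $g$ lies in $\Lambda$ and has $\operatorname{st}g=0$.

It follows that $X\cap\ker\pi$ has codimension at least $\dim Y_C$ in $\ker\pi$. Therefore

$$w_C=\Big(\sum_iv_{C_i}-v_C\Big)+\big(\dim\ker\pi-\dim(X\cap\ker\pi)\big)\ge\sum_iv_{C_i}-v_C+\dim Y_C.\qquad□$$

### A.5 Proof of Lemma 5

Choose real linear coordinates $(x,y)$ in which the points $z_i$ have distinct first coordinates $x_i$. The property in Lemma 3 does not depend on this choice.

Write $P=\sum_\beta P_\beta(x)y^\beta$, so that $\deg P_\beta<m-|\beta|$, and fix a monomial order on the indices $\beta$. For a subspace $I\subseteq\mathcal P$, let

$$I_\beta=\{P_\beta:\ P\in I,\ P_{\beta'}=0\text{ for all }\beta'\text{ later than }\beta\}.$$

Then $\dim I=\sum_\beta\dim I_\beta$.

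Take $I=W_{C_i}^\perp$. By Lemma 3 applied to $x$, the space $I_\beta$ is an ideal of $\mathbb R[x]/(x^{m-|\beta|})$. It is therefore generated by $x^{b^i_\beta}$ for some $0\le b^i_\beta\le m-|\beta|$. By Lemma 3 applied to $y_j$, the truncation of $x^{b^i_\beta}$ belongs to $I_{\beta+e_j}$ whenever $|\beta|<k$. Thus $b^i_{\beta+e_j}\le b^i_\beta$. So $b^i$ is a staircase, and $|b^i|=\operatorname{codim}I=w_{C_i}$.

Now let $P\in Y_C^\perp$, and let $\beta$ be the last index with $P_\beta\ne0$. The translate $P(z_i+\cdot)$ lies in $W_{C_i}^\perp$. It has the same last index, with coefficient $P_\beta(x_i+\cdot)$. Hence $\prod_i(x-x_i)^{b^i_\beta}$ divides $P_\beta$, and

$$\dim(Y_C^\perp)_\beta\le\max\Big\{0,\ m-|\beta|-\sum_ib^i_\beta\Big\}.$$

Summing over $\beta$ and subtracting from $D$ gives the result. □

### A.6 Growth of staircases

**Lemma 8.** *Let $b,b'$ be staircases with $|b|=L_q+a$ and $|b'|=L_q+a'$, where $1\le a,a'<\ell_{q+1}$. Then*

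$$|b\oplus b'|\ge L_q+\min\{a+a',\ \ell_{q+1}\}.$$

*Proof.* Since $\ell_{q+1}\ge2$, either $n=2$ or $q\le1$. In both cases $\ell_{q+1}=m-q$, and there is exactly one index $\beta$ of each degree below $q$. For $j\le q$, the indices of degree below $j$ therefore contribute at most $L_j$ to any staircase.

Put $c=b\oplus b'$. Call $\beta$ *full* if $c_\beta=m-|\beta|$. At an index that is not full, $c_\beta=b_\beta+b'_\beta$. If $\beta$ is full and has degree $j$, then $c\ge m-j\ge1$ along a coordinatewise increasing path from $0$ to $\beta$. Such a path has one index of each degree up to $j$.

*Case 1: All indices of degree below $q$ are full.* They contribute $L_q$ to $|c|$. If no other index is full, the other indices contribute at least $a+a'$. If an index of degree $j\ge q$ is full, the part of its path from degree $q$ onward contributes at least $(j-q)+(m-j)=\ell_{q+1}$.

*Case 2: Some index of degree below $q$ is not full.* Let $i<q$ be the least such degree. If no index of degree above $i$ is full, then

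$$|c|\ge L_i+(|b|-L_i)+(|b'|-L_i)\ge L_q+a+a'.$$

Otherwise, take a full index of least degree $j>i$. The indices of degrees $i,\dots,j-1$ on its path are not full. At these indices, $2c_\beta\ge b_\beta+b'_\beta+(m-j)$. At all other indices, $2c_\beta\ge b_\beta+b'_\beta$. Hence

$$2|c|\ge|b|+|b'|+(j-i)(m-j).$$

Both factors of the last term are positive integers, so their product is at least $m-i-1\ge\ell_{q+1}$. Thus $|c|\ge L_q+\tfrac12(a+a'+\ell_{q+1})$, which implies the claim. □

### A.7 Proof of Lemma 6

(i) Write $w=L_q+a$ and $\ell=\ell_{q+1}$. If $a+1<\ell$, the two sides are equal. If $a+1=\ell$, the claim is $\ell+v\le(\ell+1)v$, which holds for $v\ge1$.

(ii) Monotonicity in $v$ is clear. By (i), $G(w,v)\le G(w,v+1)\le G(w+1,v)$.

(iii) Assume $|b'|\le|b|=L_q+a$. If $|b'|\le L_q$, then $G(|b'|,v')\le\Pi_qv'$ by (ii). The left side is then at most $G(|b|,v+v')$, and $|b|\le|b\oplus b'|$ finishes this case.

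Otherwise $|b'|=L_q+a'$ with $1\le a'\le a<\ell=\ell_{q+1}$, and the left side equals $\Pi_q(a+a'+v+v')$. We apply Lemma 8 and (ii).

- If $a+a'<\ell$, the right side is at least $G(L_q+a+a',v+v')$, which equals the left side.
- If $a+a'\ge\ell$, the right side is at least $\Pi_q(\ell+1)(v+v')\ge\Pi_q(2\ell+v+v')$, which exceeds the left side. □

### A.8 Proof of Lemma 7

We use the following observation. If $P\in\mathcal P$ and $\theta$ is the cutoff of Appendix A.1, then $[\theta(\cdot/\rho)P]\to0$ as $\rho\to\infty$. Any polynomial in $\mathcal P$ with the values required in (b) can therefore be turned into a suitable $H$. We proceed by induction on $i$.

*Base case.* Take $\Gamma=\{0\}$, $S=\{0,\dots,m\}\times\Gamma$, and the weights $(-1)^j\binom mj$. Property (a) is the usual bound on an $m$-th difference. The values required in (b) are annihilated by $\mu$, so they are attained by a polynomial in $x$ of degree at most $k$. Properties (c) and (d) are clear.

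*Induction step.* Let $(\Gamma,S,\mu)$ satisfy the lemma for $i$ and $\varepsilon/5$. Put $d=d_{i+1}$ and $\lambda=\lambda_{i+1}=m-d$, so that $r_{d-1}\le i<r_d$.

By (d), some nonzero polynomial $Q(y)$ of degree $d$ vanishes on $\Gamma$, and none of smaller degree does. Fix $p_0=(x_0,\gamma)\in S$. If $P\in\mathcal P$ vanishes on $S\setminus\{p_0\}$, then it vanishes at $p_0$ by (a), and on $\mathbb R\times\Gamma$ by (c). The coefficient of each power of $x$ in $P$ is then zero or has degree at least $d$ in $y$. We conclude that

$$P=0\text{ on }S\setminus\{p_0\}\quad\Longrightarrow\quad P=0\text{ on }\mathbb R\times\Gamma\ \text{ and }\ \deg_xP<\lambda. \tag{4}$$

Take the copies $S+(jR,0)$ for $j=0,\dots,\lambda$, with weights $\omega_j\mu$, where $\omega_j=(-1)^j\binom\lambda j$. Call the combined weight vector $\mu^0$. Choose $R$ so large that the copies are disjoint and each function from (b), translated with its copy, vanishes near all other copies.

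Next choose $\gamma'$ with $Q(\gamma')\ne0$ and with $\delta=|\gamma'-\gamma|$ small. Constants in $O(\delta)$ may depend on all earlier choices. In copy $j$, move the point $p_j=(x_0+jR,\gamma)$ to $p'_j=(x_0+jR,\gamma')$, keeping its weight. Call the new set $S'$, and put $\Gamma'=\Gamma\cup\{\gamma'\}$.

On $\mathcal P$, the moved weights act as the functional

$$e(P)=\mu_{p_0}\sum_j\omega_j\big(P(p'_j)-P(p_j)\big),$$

which has size $O(\delta)$. By (4), $e(P)=0$ whenever $P$ vanishes on $S\setminus\{p_0\}$. Hence $e$ is a combination of evaluations at the points of $S\setminus\{p_0\}$, with coefficients $O(\delta)$. Subtracting these coefficients from the weights gives a vector $\mu'$ on $S'$ that annihilates $\mathcal P$. For small $\delta$, all its entries are nonzero. We verify the four properties for $(\Gamma',S',\mu')$.

(a) The functional $\mu'-\mu^0$ annihilates $\mathcal P$, so we may subtract from $F$ its Taylor polynomial at the origin. On a fixed ball containing all points, the remainder and its Lipschitz constant are bounded by a constant times $[F]$. Thus $|(\mu'-\mu^0)(F)|\le O(\delta)[F]$. For small $\delta$, property (a) holds with $A_{i+1}=2^\lambda A_i+1$.

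(b) Suppose first that $p$ and $q$ lie in the same copy $j$. The old function, translated and divided by $\omega_j$, has the required values up to errors $O(\delta)$. Adding bump functions with seminorm $O(\delta)$ removes these errors. For small $\delta$ we obtain $[H]\le2\varepsilon/5$.

Suppose next that $p$ and $q$ are both moved points. Their weights were not corrected, so the values required at $p'_0,\dots,p'_\lambda$ form a vector orthogonal to $\omega$. They are therefore attained by $Q(y)u(x)$ for some $u$ of degree below $\lambda$. This polynomial lies in $\mathcal P$ and vanishes at all unmoved points. Cutting it off gives $[H]\le\varepsilon/5$.

For general $p$ and $q$, add at most two functions of the first kind and one of the second.

(c) If $P\in\mathcal P$ vanishes on $S'$, then (4) applies. So $P$ vanishes on $\mathbb R\times\Gamma$, and $P(\cdot,\gamma')$ has degree below $\lambda$. The latter has $\lambda+1$ zeros and therefore vanishes identically.

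(d) In degrees below $d$, the set $\Gamma$ already imposes the maximal number of conditions. In degrees at least $d$, the polynomial $Q$ shows that $\gamma'$ imposes one further independent condition.

Since $|S'|=(\lambda+1)|S|$, the induction is complete. □
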